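\documentclass[10pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\ep}{\varepsilon}
\newcommand{\ca}{c_{\rm area}}
\newcommand{\bd}{\mathbf d}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Difference operators and Siegel--Veech constants]{Difference operators on $2$-quotients and Siegel--Veech constants of quadratic differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05A17, 05E10, 32G15, 37D40}
\keywords{Littlewood decomposition, difference operator, pillowcase cover, Siegel--Veech constant}

\begin{document}
\begin{abstract}
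Difference operators on the $2$-quotients of a partition are used to compute the area Siegel--Veech constant of every stratum of quadratic differentials with at most simple poles. We deduce that this constant tends to $1/4$ in large genus $g$, uniformly over the non-hyperelliptic components with at most $g^{1/20}$ poles. This proves a conjecture of Aggarwal, Delecroix, Goujard, Zograf and Zorich, previously known for principal strata. It also determines the sums of Lyapunov exponents of these components up to a vanishing error.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Goal}
We want to count flat cylinders on a random half-translation surface of large genus whose singularities have prescribed orders. We write this count as an average over partitions, with a weight that treats odd and even hook lengths in opposite ways, and we evaluate the average through the Littlewood decomposition. The limit is given in Theorem~\ref{th:main} and the exact value in Theorem~\ref{th:exact}.

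\subsection{Basic definitions}
Let $\bd=(d_1,\dots,d_n)$ have entries in $\{-1,1,2,\dots\}$ and sum $4g-4$. The \emph{stratum} $\mathcal Q(\bd)$ consists of the quadratic differentials in genus $g$ that have labelled singularities of orders $d_i$ and are not squares. Put
$$k_i=(d_i+2)/2,\qquad N=k_1+\dots+k_n=2g-2+n=\dim\mathcal Q(\bd).$$
The $i$-th singularity is called \emph{odd} or \emph{even} according to the parity of $d_i$. We write $r$ for the number of poles and $n_e$ for the number of even singularities.

On a surface of area $1$, add up the areas of the maximal flat cylinders of perimeter at most $L$. The Masur--Veech mean of this sum, over a stratum or one of its components, is $\pi\ca L^2$. This defines the \emph{area Siegel--Veech constant} $\ca$. Marked regular points do not affect it, so we have excluded $d_i=0$. By \cite{EKZ}, the Lyapunov exponents of the Hodge bundle over a component satisfy
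\begin{equation}\label{eq:EKZ}
\lambda_1^++\dots+\lambda_g^+=\frac1{24}\sum_i\frac{d_i(d_i+4)}{d_i+2}+\frac{\pi^2}{3}\ca .
\end{equation}

\subsection{01-sequences, Littlewood decomposition and pillowcase averages}
We record the 01-sequence of a partition $\lambda$ by the set $S=S(\lambda)=\{\lambda_j-j+\frac12:j\ge1\}$, whose elements are called \emph{particles}. The hook lengths are the positive differences $s-s'$ with $s\in S$ and $s'\notin S$. Let
$$\mathbb A=2\Z+\tfrac12,\quad \mathbb B=2\Z-\tfrac12,\quad A=S\cap\mathbb A,\quad B=S\cap\mathbb B .$$
Then $A$ and $B$ encode the two quotients in the Littlewood decomposition at $t=2$ (see \cite{Mac}). An even hook belongs to one quotient, while an odd hook links the two. If the $2$-core of $\lambda$ is empty, set
$$G_\lambda=\prod_{h\ \rm even}h^{-1},\qquad b_\lambda=G_\lambda\prod_{h\ \rm odd}h,$$
where $h$ runs over hook lengths. Otherwise set $b_\lambda=0$. Eskin and Okounkov \cite{EO2} showed that averages with weight $b_\lambda^2$ count lattice points in $\mathcal Q(\bd)$.

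\subsection{Siegel--Veech constants in large genus}
For Abelian differentials $\ca$ tends to $1/2$. Chen, M\"oller and Zagier \cite{CMZ} proved this for principal strata by means of hook-length statistics, and the general case is in \cite{Ag1,CMSZ}. For quadratic differentials, Aggarwal, Delecroix, Goujard, Zograf and Zorich \cite[Conjecture 2]{ADGZZ} predicted that $\ca\to1/4$ uniformly over the non-hyperelliptic components with at most $\log g$ poles. Aggarwal \cite{Ag3} proved this limit for the principal strata $\mathcal Q(1^{4g-4+r},-1^r)$ with $r$ fixed.

For a general stratum, Goujard \cite{G1} expressed $\ca$ through volumes of boundary strata, and Goujard and M\"oller \cite{GM} proved quasimodularity of the associated weighted counts. Formulas for the volumes of odd strata appear in \cite{CMS,DGY} (see also \cite{MP}), and volumes with many poles are studied in \cite{RZ}.

\subsection{Difference operators and main result}
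Dehaye, Han and Xiong \cite{DHX} studied the difference operator that adds a $t$-hook. They showed that it preserves the products of $G_\lambda$ with polynomial functions of the quotients, with control on the degree. They also showed that the change in the hooks not divisible by $t$ is read from the corners of the \emph{other} quotients. We use both ideas at $t=2$, in Theorem~\ref{th:top} and Lemma~\ref{le:corner}. Our operator is
$$D\varphi(\lambda)=\sum_{\lambda^-}\pm\varphi(\lambda^-),$$
where $\lambda/\lambda^-$ runs over the removable dominoes and vertical dominoes get the minus sign. The following theorem is proved in Section~\ref{sec:large}.

\begin{thm}\label{th:main}
Let $\mathcal Q$ be a non-hyperelliptic component of a stratum of genus $g\ge5$ with at most $g^{1/20}$ poles. Then
$$\ca(\mathcal Q)=\tfrac14+O(g^{-1/5}),$$
with an absolute implied constant. In particular, Conjecture~2 of \cite{ADGZZ} holds.
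\end{thm}

We have not optimized the two exponents. By \eqref{eq:EKZ} we get the next result.

\begin{cor}
For the same components,
$$\lambda_1^++\dots+\lambda_g^+=\frac1{24}\sum_i\frac{d_i(d_i+4)}{d_i+2}+\frac{\pi^2}{12}+O(g^{-1/5}).$$
\end{cor}

\subsection{An explicit formula and small strata}
Let $e_1,\dots,e_n$ be commuting variables with $e_i^2=0$. We write $F[J]$ for the coefficient of $\prod_{i\in J}e_i$ in $F$, and $F[\bd]$ when $J$ is the full set. The polynomial part of a Laurent series is denoted by $[\,\cdot\,]_+$.

For formal variables $u=(u_0,u_1,\dots)$, let $\xi(x)$ solve $\xi=x+\sum_ju_j\xi^j$. Consider the measures $d\mu=dx/(2\pi\cosh x)$ and $d\nu=dx/(2\cosh^2x)$ on $\mathbb R$. Define $\Omega(u)$ by $\Omega(0)=0$ and the first formula below, and put
\begin{gather*}
\frac{\partial\Omega}{\partial u_j}=\int\frac{\xi^{j+1}}{j+1}\,d\nu,\qquad
\Theta_0=\iint\log\frac{\xi(x)-\xi(x')}{x-x'}\,d\mu\,d\mu,\qquad \fm_j=\int\frac{\xi^j}{j}\,d\mu,\\
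y(x)=\sum_ly_lx^{-l}=\exp\Bigl(-\sum_{j\ge1}\fm_jx^{-j}\Bigr),\qquad 1/y(x)=\sum_l\bar y_lx^{-l}.
\end{gather*}
For further variables $X=(X_0,X_1,\dots)$ and $\zeta^2=x$, put
\begin{gather*}
w(x)=x\exp\Bigl(-\sum_{j\ge0}X_jx^{-j-1}\Bigr),\qquad f(X)=-\sum_{d_i\ \rm even}\frac{e_i}{k_i}[x^{-1}]w^{k_i},\\
\sum_{l\ \rm odd}t_l\zeta^l=\sum_{d_i\ \rm odd}e_iw^{k_i},\qquad \sum_lH_l\zeta^l=\exp\sum_{l>0}t_l\zeta^l .
\end{gather*}
For $i,j\ge0$ let
\begin{align}
\mathsf K_{ij}&=\tfrac12\bar y_{i+1}\bar y_j+\tfrac12\Bigl(\sum_{l=0}^{j-1}-\sum_{l=0}^{i}\Bigr)\bar y_ly_{i+j+1-l},\label{eq:K}\\
\mathsf S_{ij}&=\sum_{l=0}^{2j}(-1)^lH_lH_{2i+2j+2-l}=-\sum_{l=0}^{2i+1}(-1)^lH_lH_{2i+2j+2-l},\label{eq:S}\\
\Theta(u,X)&=\Theta_0+\tfrac12\sum_{l>0}l\,t_lt_{-l}+\log\det(1+\mathsf K\mathsf S^{T}).\label{eq:Theta}
\end{align}
We abbreviate $\partial=\partial/\partial u_0$, taken at fixed $X$. After differentiation, every function is evaluated at the solution of
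\begin{equation}\label{eq:saddle}
u=\nabla f(X),\qquad X=\nabla\Omega(u),
\end{equation}
which exists and is unique because the $e_i$ are nilpotent. Finally, set
\begin{equation}\label{eq:V}
\cV=\Theta-\tfrac14\log\det(1-f''\Omega''),
\end{equation}
where the primes denote Hessians. Let $\dot\cV$ be the derivative of $\cV$ at $\eta=0$ when $\Omega$ is replaced by $\Omega+\eta\,\partial^2\Omega$ in \eqref{eq:saddle} and \eqref{eq:V}. Each coefficient of these series is a finite sum.

\begin{thm}\label{th:exact}
For every nonempty stratum,
$$4\,\ca(\mathcal Q(\bd))=\frac{\bigl(\partial^2\Theta+\frac14(\partial\Theta)^2+\frac12\dot\cV\bigr)[\bd]}{\cV[\bd]}.$$
\end{thm}

\emph{Example.} The first three cases give the known values.
$$\begin{array}{c|cccc|c}
\bd&\cV&\partial^2\Theta&(\partial\Theta)^2&\dot\cV&\ca\\ \hline
(-1^4)&\pi^2/16&0&3/2&0&3/(2\pi^2)\\
(2,-1^2)&\pi^2/12&1&1/2&-1&15/(8\pi^2)\\
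(2,2)&\pi^2/8&4&1/2&-6&9/(4\pi^2)
\end{array}$$

The denominator $\cV[\bd]$ is the Masur--Veech volume up to an elementary factor. Its growth, which is the subject of \cite[Conjecture 1]{ADGZZ}, is needed here, and we estimate it together with the numerator.

\section{Pillowcase covers and the domino operator}\label{sec:covers}
We begin by reducing $\ca$ to averages that involve only $D$ and $D^2$.

The pillowcase is $(\mathbb C/\Z[i])/{\pm1}$. It has perimeter $1$ and height $1/2$, and its top and bottom edges each join two corners. Fix a top corner. For each even singularity fix a point $z_i$, these points being distinct and avoiding the corners and the bottom edge.

We consider connected covers with a labelled point of ramification index $2k_i$ over the chosen corner for each odd singularity, and one of index $k_i$ over $z_i$ for each even singularity. All other points over the corners have index $2$, and there is no further ramification. A cover has weight $e^{-\ep\deg}/|{\rm Aut}|$.

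Let $\cC$ be the total weight of the covers on which $dz^2$ does not pull back to a square. These covers lie in $\mathcal Q(\bd)$. Let $\sigma$ be the monodromy along a horizontal circle just above the bottom edge. An $\ell$-cycle of $\sigma$ is a closed geodesic of length $\ell$. Let $\cC^{\rm n}_\ell$ (resp.\ $\cC_\ell^{\rm s}$) count the same covers with a marked nonseparating (resp.\ separating) $\ell$-cycle. None of these counts depends on the $z_i$.

\begin{lem}\label{le:thin}
We have $4\ca=\lim_{\ep\to0}(2\cC_2^{\rm n}+\frac12\cC_2^{\rm s})/\cC$.
\end{lem}
\begin{proof}
Average over the $z_i$. The covers then form an $SL_2(\Z)$-invariant family, cut out by a lattice condition on periods. After rescaling they equidistribute as $\ep\to0$, and $\ep^N\cC$ has a positive limit \cite{EO2,G2}. The Siegel--Veech constant of such a family is $3/\pi^2$ times the mean of $\sum h/\ell$, summed over the horizontal cylinders with height $h$ and perimeter $\ell$ \cite{EKZ,CMZ}. It converges to $\ca$, because cylinder counts are uniformly integrable over all $SL_2(\mathbb R)$-invariant probability measures (\cite{EM}; see Eskin's appendix to \cite{Ch}).

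A cylinder contains $2h+O(1)$ cycles of $\sigma$. The sum $\sum1/\ell$ over cylinders is bounded, and it tends to $0$ in probability by equidistribution. Hence
\begin{equation}\label{eq:sv}
\ca=\frac{3}{2\pi^2}\lim_{\ep\to0}\sum_{\ell\ge1}\frac{\cC^{\rm n}_\ell+\cC^{\rm s}_\ell}{\ell\,\cC}.
\end{equation}

Now put the $z_i$ on the top edge. A cover consists of $N$ horizontal saddle connections and some number $c$ of cylinders with integer heights $h_j$ and perimeters $\ell_j$. Its degree is $2\sum h_j\ell_j$. Fix one of the finitely many combinatorial types, including the direction along the top edge in which each separatrix leaves its singularity. The length vector $a$ of the saddle connections then ranges over the positive points of a translate of $\Z^N$ for which the two boundaries of every cylinder have equal length. The heights are free, and cylinder $j$ has $\ell_j$ twists.

The equations on $a$ are given by the incidence matrix of a connected signed graph, with cylinders as vertices and saddle connections as edges. If a connected signed graph is balanced, the columns of this matrix span a saturated lattice. Otherwise they span all integer vectors with even sum. Our graph is unbalanced because the differential is not a square. So the integer solutions form a lattice $\Lambda$ of rank $N-c$.

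Let the marked cylinder be the first, and split its vertex in two. If the graph stays connected, then $\ell_1=1$ has a real solution, hence an integer one in both cases above. Thus $\ell_1(\Lambda)=\Z$. If the graph splits, each side is unbalanced, since otherwise its equations force $\ell_1=0$. Thus $\ell_1(\Lambda)=2\Z$. In this case $\ell_1$ is even on every cover of the type. Indeed, the total length of the cylinder boundaries on one side is the number of sheets of that side near the second top corner, which is even, and these boundaries are paired except for one.

Up to its symmetry factor, the type contributes
$$\sum_{a:\ \ell_1=\ell}\frac{2\ell e^{2\ep\ell}}{(e^{2\ep\ell}-1)^2}\prod_{j>1}\frac{\ell_j}{e^{2\ep\ell_j}-1}.$$
The sum is over part of an affine lattice of rank $N-c-1$, so it is $O(\ep^{-N}/\ell)$ uniformly in $\ell$. After multiplication by $\ell\ep^N$, it is a Riemann sum for an integral over the face $\ell_1=0$ of the cone of lengths. The integral vanishes unless this face is a facet. For a facet, the coordinates that vanish on it are positive multiples of $\ell_1$ and impose no condition. The limit is therefore the same for all attained values of $\ell$. Dominated convergence in \eqref{eq:sv}, with $\sum\ell^{-2}=\pi^2/6$, finishes the proof.
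\end{proof}

Let $\mathbf f_k(\lambda)$ be the central character of the class of $k$-cycles, and let $\upsilon(\lambda)$ be the number of hooks of length $2$. Let $\delta$ be the specialization of power sums with $p_2=1$ and all others $0$. Then $s_\lambda(\delta)=\pm G_\lambda$ if the $2$-core is empty, and $s_\lambda(\delta)=0$ otherwise. For odd $k$ put $p_k=k\sum_{2k_i=k}e_i\ep^{k_i}$, and define
$$\mathbf G=\frac{s_\lambda(\delta+p)}{s_\lambda(\delta)},\qquad \mathbf F=\exp\sum_{d_i\ \rm even}e_i\ep^{k_i}k_i\mathbf f_{k_i}.$$
Working modulo $\tau^3$, let
$$Z=\sum_\lambda e^{-\ep|\lambda|}\,\mathbf F\mathbf G\,b_\lambda\,(e^{\tau D}b)_\lambda,\qquad
Z_E=\sum_\lambda e^{-2\ep|\lambda|}\,\mathbf F^2(1+\tau^2\upsilon),$$
and $\mathcal W=\log Z-\frac12\log Z_E$.

\begin{lem}\label{le:W}
Put $\kappa=\ep^N\prod_{d_i\ \rm odd}2k_i\prod_{d_i\ \rm even}k_i$. At $\tau=0$ we have
$$\mathcal W[\bd]=\kappa\,\cC,\qquad \partial_\tau^2\mathcal W[\bd]=2\kappa\,\cC_2^{\rm n},\qquad(\partial_\tau\mathcal W)^2[\bd]=2\kappa\,\cC_2^{\rm s}.$$
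\end{lem}
\begin{proof}
Cut the pillowcase along the circle defining $\sigma$. By Burnside's formula, the covers of the upper piece, sorted by the cycle type of $\sigma$, are generated by $\sum\mathbf F\mathbf Gb_\lambda s_\lambda$. Those of the lower piece are generated by
\begin{equation}\label{eq:B}
\sum_\lambda b_\lambda s_\lambda=\exp\sum_{\ell\ge1}p_\ell^2/2\ell,
\end{equation}
since a product of two fixed-point-free involutions has its cycles in equal pairs. Gluing is the Hall scalar product, and $D$ corresponds to multiplication by $p_2$. Thus $\log Z$ counts connected covers in which each factor $\tau$ is a free boundary of length $2$.

Twice the number of $2$-cycles acts as $2p_2\,\partial/\partial p_2$, which multiplies \eqref{eq:B} by $p_2^2$. This amounts to cutting along the marked geodesic. The result is one piece with two boundaries, or two pieces with one boundary each, according as the geodesic is nonseparating or separating.

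It remains to remove the squares. Each has two factorizations through the torus, with half the degree and half the number of $2$-cycles, and its closed geodesics are nonseparating. Each $z_i$ has two lifts to the torus, and the diagonal entry of $2p_2\,\partial/\partial p_2$ at $s_\lambda$ is $\upsilon(\lambda)$. So the squares contribute $\frac12\log Z_E$.
\end{proof}

\section{Polynomiality under the Littlewood decomposition}
In this section we find the leading terms of $\mathbf F$ and $\mathbf G$ as functions of the two quotients. That these are polynomial functions is due to Kerov and Olshanski for $\mathbf f_k$, and to Eskin and Okounkov \cite{EO2} for $\mathbf G$.

Let $S\subset\Z+\frac12$ differ from $S_0=S(\emptyset)$ in finitely many places. Put
$$P_j=\sum_{s\in S\setminus S_0}s^j-\sum_{s\in S_0\setminus S}s^j,\qquad
\phi_A(z)=\prod_{a\in A\setminus S_0}(z-a)\prod_{a\in(S_0\cap\mathbb A)\setminus A}(z-a)^{-1},$$
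and define $\phi_B$ in the same way. Let $m(S)$ be the degree of $\phi_A/\phi_B$. We call $S$ \emph{balanced} if $m(S)=0$. This means that $S=S(\lambda)+c$, with $c$ even and $\lambda$ of empty $2$-core. For $S=S(\lambda)+c$ we have $P_0=c$ and $P_1=|\lambda|+c^2/2$.

Set $X_j=\ep^{j+1}P_j$. For balanced $S$, expand $\phi(x)=(\phi_A/\phi_B)(x/\ep)$ at infinity and define
$$\sum_{i,j\ge0}\mathsf k_{ij}x^{-i-1}x'^{-j-1}=\frac{\phi(x)/\phi(x')-1}{x'-x}.$$
By Giambelli's formula, the minors of $\mathsf k$ span the polynomials in the coefficients of $\phi$.

\begin{thm}\label{th:top}
Up to polynomials in $\ep$, $X$ and the coefficients of $\phi$ that are divisible by $\ep$, we have
$$\log\mathbf F=f(X)/\ep,\qquad \mathbf G=\exp\Bigl(\tfrac12\sum_{l>0}l\,t_lt_{-l}\Bigr)\det(1+\mathsf k\mathsf S^T).$$
The first formula holds for all $S$, with a remainder not involving $\phi$. The second holds for balanced $S$.
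\end{thm}
\begin{proof}
Frobenius' formula, centered at the middle of the rim hook, reads
$$k\mathbf f_k=-\frac1k[z^{-1}]\prod_{j=1}^k\Bigl(z+\frac{k+1}2-j\Bigr)\frac{(\phi_A\phi_B)(z-k/2)}{(\phi_A\phi_B)(z+k/2)}.$$
At $z=x/\ep$ the series on the right is $\ep^{-k}w^k(1+O(\ep^2))$. This gives the first formula.

For the second we use a Toeplitz determinant in the style of \cite{Wi}. Consider pairs of Laurent series in $1/z$, and let $\Pi$ project onto negative powers. Let $L$ be an operator with nilpotent coefficients that raises degrees by a bounded amount. On the image of $\Pi$, the operator $\Pi e^Le^{-\Pi L}-1$ kills all series of low enough degree. So
$$\mathcal T(L)=\det(\Pi e^Le^{-\Pi L})$$
is a polynomial in finitely many entries of $L$.

Suppose that $L_0$ preserves pairs of polynomials and exchanges the two components. Let $\Psi=\diag(\Psi_1,\Psi_2)$, with both entries monic of degree $M$, and let $E$ be the space of pairs of polynomials of degree less than $M$. Then
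\begin{equation}\label{eq:red}
\mathcal T(\Psi^{-1}L_0\Psi)=\det\nolimits_E\bigl(v\mapsto e^{L_0}v\bmod\Psi\bigr).
\end{equation}
Indeed, $\Psi^{-1}E$ is stable under $\Pi L$ and $\Pi e^L$, and on the quotient $\Pi e^L$ agrees with $e^{\Pi L}$. On $\Psi^{-1}E$ the trace of $\Pi L$ is zero.

Now keep only the particles $s>-2M$, for large $M$, and write $l=s+2M-\frac12$. To a pair of polynomials attach the function of $s$ that equals the first polynomial on $\mathbb A$ and the second on $\mathbb B$, divided by $2^{\lfloor l/2\rfloor}\lfloor l/2\rfloor!$. The shift $s\mapsto s-1$ acts by
$$\mathsf T(v_1,v_2)=\bigl((z+2M-\tfrac12)v_2(z-1),\ v_1(z-1)\bigr).$$
The Jacobi--Trudi columns of $s_\lambda(\delta)$ are the functions $\mathsf T^j(1,0)$, and those of $s_\lambda(\delta+p)$ are their images under $e^{L_0}$, where $L_0=\sum p_k\mathsf T^k/k$. Let $\Psi_1$ and $\Psi_2$ vanish at the retained particles of $A$ and $B$. Evaluation at the particles is reduction modulo $\Psi$, so $\mathbf G$ equals \eqref{eq:red}. The factors coming from $S_0$ telescope, and
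$$\Psi^{-1}\mathsf T\Psi(v_1,v_2)=\Bigl((z-\tfrac12)\frac{\phi_B(z-1)}{\phi_A(z)}v_2(z-1),\ \frac{\phi_A(z-1)}{\phi_B(z)}v_1(z-1)\Bigr).$$

Substitute $z=x/\ep$, rescale the second component, and identify a pair with $v_1(\zeta^2)+\zeta v_2(\zeta^2)$. The entries of $\ep^{1/2}\Psi^{-1}\mathsf T\Psi$ become polynomials in $\ep$, $X$ and the coefficients of $\phi$. At $\ep=0$ this operator is $\Phi^{-1}w^{1/2}\Phi$, where $\Phi=\diag(1,1/\phi)$. So we must compute $\mathcal T(L_++L_-)$ for $L_\pm=\Phi^{-1}\sum_{\pm l>0}t_l\zeta^l\,\Phi$.

These two operators commute, and $L_-$ preserves the image of $\Pi$. By the Baker--Campbell--Hausdorff formula,
$$\mathcal T(L_++L_-)=\mathcal T(L_+)\exp\tfrac12\tr[\Pi L_+,L_-].$$
The trace equals $[x^{-1}]\tr(L_-\partial_xL_+)$. This residue does not depend on $\Phi$, since $L_\pm$ commute, and it equals $\sum_{l>0}l\,t_lt_{-l}$.

To find $\mathcal T(L_+)$ we may assume that $x^M/\phi$ is a polynomial, and apply \eqref{eq:red} with $\Psi=x^M\Phi$. Reduction sends $\zeta^{2M+2i}$ to $0$ and $\zeta^{2M+2i+1}$ to $\sum_j\mathsf k_{ij}\zeta^{2M-1-2j}$. Multiplication by $\sum H_l\zeta^l$, truncated to $E$, is unipotent. Its inverse is truncated multiplication by $\sum(-1)^lH_l\zeta^l$. This inverse, followed by the full multiplication, sends $\zeta^{2M-1-2j}$ to itself plus terms outside $E$, in which $\zeta^{2M+2i+1}$ has coefficient $\mathsf S_{ij}$. Hence $\mathcal T(L_+)=\det(1+\mathsf k\mathsf S^T)$.
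\end{proof}

\section{Pillowcase averages}
We now average the functions of the previous section, with the exponential of a linear form in $X$ added to the weight. Throughout, we work modulo terms of high degree in finitely many $u_j$, and all estimates are coefficientwise. The method is the discrete Riemann--Hilbert approach of \cite{Bo,BKMM}.

Put $V(x)=x-\sum u_jx^j$ and $\omega(z)=e^{-V(\ep z)}$. Let
$$\gamma(z)=\frac{\Gamma(z/2+1/4)}{\Gamma(z/2+3/4)},\qquad \Xi=\gamma\,\phi_A/\phi_B .$$
The function $\Xi$ has its zeros on $A$ and its poles on $B$. For the particles with $|s|<2M$, consider the weight
$$W_M(S)=\frac{\prod_{a<a'}(a-a')^2\prod_{b<b'}(b-b')^2}{\prod_{a,b}(a-b)^2}\prod_s\frac2\pi\omega(s).$$
Since $\prod(z-a)/\prod(z-b)\sim M^{1/2}\Xi(z)$, the limit $W(S)$ of $M^{-m(S)}W_M(S)/W_M(S_0)$ exists. It satisfies
\begin{equation}\label{eq:add}
W(S\cup a)=\tfrac2\pi\omega(a)\Xi(a)^2W(S),\qquad W(S\cup b)=\tfrac2\pi\omega(b)\Xi(b)^{-2}W(S).
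\end{equation}
For balanced $S$ we claim that
$$W(S)=b_\lambda^2\,\omega(S),\qquad \omega(S)=e^{-\ep P_1+u\cdot X/\ep}.$$
For $c=0$, write the odd and even hook products through differences of particles. The remaining double factorials have ratio tending to $1$ as $M\to\infty$. The shift of $S$ by $2$ introduces no constant, because $\gamma(\frac12)/\gamma(\frac32)=\pi/2$.

Let $\mathcal Z(u)$ be the sum of $W$ over balanced sets, and let $\langle\cdot\rangle$ denote the corresponding mean. Define
$$Y=\frac1{\mathcal Z}\begin{pmatrix}\sum_{m=0}W\Xi&\sum_{m=-1}W\Xi\\ \sum_{m=1}W/\Xi&\sum_{m=0}W/\Xi\end{pmatrix},\qquad
I(z)=\begin{pmatrix}0&\cot\frac\pi2(z+\frac12)\\ \cot\frac\pi2(z-\frac12)&0\end{pmatrix}.$$
Note that $I^2=-1$. All these sums converge. Indeed, \eqref{eq:B} gives $\sum_{|\lambda|=j}b_\lambda^2=e^{O(\sqrt j)}$, and $\phi_A/\phi_B$ has $O(\sqrt{P_1})$ factors. For the same reason,
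\begin{equation}\label{eq:Yinf}
Y=\diag(\gamma,1/\gamma)(1+O(1/z))
\end{equation}
at distance at least $1/4$ from $\Z+\frac12$, with a full asymptotic expansion.

\begin{lem}\label{le:det}
The matrix $(1-\omega I)Y$ is entire, $\det Y=1$, and
\begin{equation}\label{eq:giambelli}
\Bigl\langle\det\Bigl[\frac{\Xi(z_i)}{\Xi(z_j')(z_i-z_j')}\Bigr]\Bigr\rangle=\det\Bigl[\frac{(Y(z_i)Y(z_j')^{-1})_{11}}{z_i-z'_j}\Bigr].
\end{equation}
\end{lem}
\begin{proof}
By \eqref{eq:add}, the residue of the first row of $Y$ at $b\in\mathbb B$ is $\frac2\pi\omega(b)$ times the value of the second row. At $a\in\mathbb A$ the same holds with the rows exchanged. This is the first claim.

The other identities can be checked on each monomial in the $\omega(s)$, so it suffices to prove them for $W_M$. In that case $Y$ is rational and tends to $1$. Its determinant has no poles, so it equals $1$. The vector
$$\Bigl(\frac{\langle\Xi(z)/\Xi(z')\rangle}{z-z'},\ -\frac1{\mathcal Z}\sum_{m=1}\frac{W}{\Xi(z)\Xi(z')}\Bigr)^T$$
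obeys the same residue relations as the columns of $Y$. It vanishes at infinity, and has one more pole, at $z'$, with residue $(1,0)^T$. Multiplying by $Y(z)^{-1}$ and applying Liouville's theorem gives \eqref{eq:giambelli} in size one.

In any size, $W_M$ times the determinant on the left is a weighted product of two Cauchy determinants, one of which is bordered by the $z_i$ and $z'_j$. The sum over $S$ is a single bordered determinant, by expansion in principal minors. Its Schur complement gives \eqref{eq:giambelli}. This is the Giambelli compatibility of \cite{BOS}.
\end{proof}

\begin{thm}\label{th:avg}
We have $\mathcal Z(u)=\mathcal Z(0)\exp(\Omega/\ep+\Theta_0+O(\ep))$. The mean of any minor of $\mathsf k$ is the same minor of $\mathsf K$, up to $O(\ep)$.
\end{thm}
\begin{proof}
Let $\theta=\arctan e^{-V}$, $\rho=\sin^2\theta$ and $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The function $\theta$ is holomorphic near the closure of $\mathcal R=\{|\mathrm{Im}\,x|<1+|\mathrm{Re}\,x|\}$. The measure $d\tilde\mu=-\theta'dx/\pi$ is the image of $\mu$ under $\xi$. Put $\vartheta(x)=\int\log(x-x')\,d\tilde\mu(x')$, so that $e^{\vartheta}\sim x^{1/2}y(x)$ at infinity. The functions $\vartheta\mp i\theta$ on the upper and lower halves of $\mathcal R$ glue to a holomorphic function $\vartheta_0$. With $z=x/\ep$, define
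$$\mathsf P=\begin{pmatrix}1&\frac{x-1}2-\fm_1\\1&\frac{x+1}2-\fm_1\end{pmatrix},\qquad
Y^\circ=\begin{cases}e^{-\vartheta\sigma_1}\mathsf P&\text{outside }\mathcal R,\\ e^{\theta I(z)}e^{-\vartheta_0\sigma_1}\mathsf P&\text{in }\mathcal R.\end{cases}$$
Outside $\mathcal R$ one checks that $Y^\circ=\diag(x^{-1/2},x^{1/2})(1+O(1/x))$.

Consider $\mathcal E=(Y^\circ)^{-1}Y\diag((2\ep)^{-1/2},(2\ep)^{1/2})$. Since $e^{-\theta I}=\cos\theta\,(1-\omega I)$, Lemma~\ref{le:det} shows that $\mathcal E$ is holomorphic off $\partial\mathcal R$. By \eqref{eq:Yinf} it tends to $1$ outside $\mathcal R$, and it grows at most polynomially inside. On $\partial\mathcal R$ we have $I=\mp i\sigma_1+O(e^{-\pi|{\rm Im}\,x|/\ep})$. So the two boundary values of $\mathcal E$ differ by a factor $1+O(e^{-(1+|x|)/\ep})$.

By Liouville's theorem, $\mathcal E-1$ is the Cauchy integral of the jump of $\mathcal E$. The Cauchy operator is bounded on $L^2(\partial\mathcal R)$, so the jump is exponentially small in $1/\ep$, in $L^1$ with any polynomial weight. Hence $\mathcal E-1$ is exponentially small near the real axis, and so are the coefficients of its expansion at $i\infty$.

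We have $\mathsf P(x)\mathsf P(x')^{-1}=1+\frac{x-x'}2\left(\begin{smallmatrix}-1&1\\-1&1\end{smallmatrix}\right)$. Therefore \eqref{eq:giambelli} gives, coefficientwise at infinity,
$$\Bigl\langle\frac{\phi(x)}{\phi(x')}\Bigr\rangle=\frac12\Bigl(\frac{x\,y(x)}{x'y(x')}+\frac{y(x')}{y(x)}+\frac{x'-x}{x'y(x)y(x')}\Bigr)+O(\ep).$$
Subtracting $1$ and dividing by $x'-x$ yields \eqref{eq:K}. The claim on minors follows from \eqref{eq:giambelli} by expanding for $|x'_j|\gg|x_i|$ and taking negative powers of all the $x_i$.

For the first claim, let $F=e^{-\theta I}Y$. This is $e^{-\vartheta_0\sigma_1}\mathsf P\mathcal E$ times a constant matrix. For $a,a'\in\mathbb A$, take the residue of $(Y(z)Y(z')^{-1})_{11}/(z-z')$ at $z'=a$ and then set $z=a'$. The result is
\begin{equation}\label{eq:Q}
\rho(\ep a)\delta_{aa'}-\frac2\pi\cos\theta(\ep a')\sin\theta(\ep a)\,\frac{(F(a')F(a)^{-1})_{12}}{a'-a}.
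\end{equation}
At $a'=a$ this is the probability that $a\in S$. On $\mathbb B$ the probability is given by the same expression with the entry $21$.

The entries $12$ and $21$ of $F'F^{-1}$ add up to $-2\ep\vartheta_0'$, with an exponentially small error. The midpoint rule therefore gives
$$\frac{\partial\log\mathcal Z}{\partial u_j}=\frac1\ep\int x^j(\rho-1_{x<0})\,dx+\frac2\pi\int x^j\cos\theta\sin\theta\,\vartheta_0'\,dx+O(\ep).$$
The first integral is $\partial\Omega/\partial u_j$, by parts. Since $d\tilde\mu=V'\cos\theta\sin\theta\,dx/\pi$, the second term is
$$\iint\frac{x^j/V'(x)-x'^j/V'(x')}{x-x'}\,d\tilde\mu\,d\tilde\mu=\frac{\partial\Theta_0}{\partial u_j}.\qedhere$$
\end{proof}

\section{Corners, difference operators and the explicit formula}
We next insert the operator $D$ into these averages. The point is that it can be traded for operators acting on one quotient only.

For a fixed shift $c$, let $\fb(S)=\pm b_\lambda$ carry the sign of the Cauchy determinant $\det[1/(a-b)]$, with both lists decreasing. This sign changes exactly when a particle jumps over another one, that is, for a vertical domino. Let $D_A^\pm\varphi(S)$ be the sum of $\varphi$ over all moves of one particle of $A$ by $\pm2$, and define $D_B^\pm$ likewise. These operators add or remove a box in one quotient. After the change of sign, $D=D_A^-+D_B^-$. Put $D_A=D_A^++D_A^-$.

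\begin{lem}\label{le:corner}
We have $D\fb=(D_A+\frac12)\fb$ and $D^2\fb=((D_A+\frac12)^2-1)\fb$.
\end{lem}
\begin{proof}
The function $\Xi(z)/\Xi(z-2)$ is rational, and its zeros and poles are the corners of the two quotients. Its poles are the points $a+2$ for which $a\in A$ can move up, and the points $b\in B$ that can move down. By Cauchy's formula, the first move multiplies $\fb$ by half the residue, and the second by minus half the residue. The function is $1-1/z+O(z^{-2})$ at infinity. Summing the residues gives $D_B^-\fb=(D_A^++\frac12)\fb$, which is the first identity. The second follows because $D_B^-$ commutes with $D_A$, and $D_A^+D_A^--D_A^-D_A^+=1$.
\end{proof}

Write $\Omega_\tau=\Omega+\frac14\tau^2\partial^2\Omega$, and let $u+\tau$ stand for $(u_0+\tau,u_1,\dots)$.

\begin{thm}\label{th:domino}
Let $\varphi$ be a minor of $\mathsf k$ and $\bar\varphi(u)$ the same minor of $\mathsf K$. Modulo $\tau^3$,
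$$\sum_{S\ \rm balanced}\omega(S)\,\varphi\,\fb\,e^{\tau D}\fb=\mathcal Z(0)\,e^{\Omega_\tau/\ep-\tau^2/2}\Bigl((e^{\Theta_0}\bar\varphi)(u+\tau)+O(\ep)\Bigr).$$
\end{thm}
\begin{proof}
The operator $D_A$ is symmetric. So the sum with $D_A^j$ in place of $e^{\tau D}$ equals $\mathcal Z\langle\hat{\mathsf c}^j(\varphi\fb)/\fb\rangle$, where $\hat{\mathsf c}$ moves a particle from $a$ to $a'=a\pm2$ with weight $\mathsf c(a',a)=\omega(a')/\omega(a)$. We compare $\mathsf c$ with twice the identity matrix. In both cases we center $\hat{\mathsf c}$ by subtracting $\sum_a\mathsf c(a,a)\rho(\ep a)$. In the second case $\hat{\mathsf c}$ is then multiplication by
$$2\sum_{a\in\mathbb A}(1_{a\in S}-\rho(\ep a))=\mathcal N-\tfrac12+O(\ep),\qquad \mathcal N=P_0-\partial\Omega/\ep .$$

Let $S'$ be obtained by replacing one or two particles $a_j$ by $a_j'$. We extend $\fb$ antisymmetrically and count the term as zero if some $a_j\notin S$. By Cauchy's formula, $(\varphi\fb)(S')/\fb(S)$ comes from the determinant on the left of \eqref{eq:giambelli} by taking residues in the columns $a_j$, values in the rows $a_j'$, and coefficients at infinity in the remaining variables. Its mean is thus the minor of $\langle\mathsf k\rangle$ bordered by these rows and columns, with \eqref{eq:Q} as the new diagonal block.

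Set aside the terms $\rho\,\delta_{aa'}$. By the formula for $F$, each row $a'$ then carries the factor $\ep\cos\theta(\ep a')$, and each column $a$ the factor $\sin\theta(\ep a)$. What remains is a smooth function of $\ep a$ and $\ep a'$, whose derivatives grow polynomially, uniformly in $\ep$.

Expand the determinants. Centering removes the terms in which $\rho\,\delta$ joins a move to itself. For $j=2$, the terms whose new rows contribute only $\rho\,\delta$ give
\begin{equation}\label{eq:bulk}
\langle\varphi\rangle\sum_{a,a'}\mathsf c(a',a)\mathsf c(a,a')\rho(\ep a)(1-\rho(\ep a')).
\end{equation}
In every other term, for $j=1$ or $2$, each free summation comes with a factor $\ep$ and the exponentially decaying factor $\cos\theta\sin\theta$. These terms are Riemann sums of smooth functions, so replacing $\mathsf c$ by twice the identity changes them by $O(\ep)$.

Since $\partial^2\Omega=2\int\rho(1-\rho)\,dx$, the sum in \eqref{eq:bulk} is $\partial^2\Omega/2\ep+O(\ep)$ in the first case and $\partial^2\Omega/\ep+O(\ep)$ in the second. By Lemma~\ref{le:corner}, inserting $D$ and $D^2$ therefore gives $\mathcal Z$ times
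$$\langle\mathcal N\varphi\rangle+O(\ep)\quad\text{and}\quad\bigl\langle(\mathcal N^2-\partial^2\Omega/2\ep-1)\varphi\bigr\rangle+O(\ep).$$
Multiplying the weight by $e^{\tau P_0}$ replaces $u$ by $u+\tau$. Theorem~\ref{th:avg} now gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exact}]
We use the formal Laplace method. For a polynomial $q$,
\begin{equation}\label{eq:laplace}
q(\ep\nabla)e^{f(\ep\nabla)/\ep}\Bigl(e^{\Omega/\ep}(\alpha+O(\ep))\Bigr)\Big|_{u=0}=e^{\mathcal I/\ep}\Bigl(\frac{q(X)\alpha(u)}{\sqrt{\det(1-f''\Omega'')}}+O(\ep)\Bigr),
\end{equation}
where $(u,X)$ solves \eqref{eq:saddle} and $\mathcal I=f(X)+\Omega(u)-u\cdot X$. This is the usual expansion in graphs whose vertices carry derivatives of $f$ and of $\Omega$. A connected graph with $j$ independent cycles has order $\ep^{j-1}$. Trees give $\mathcal I$ and the point of evaluation, and single cycles give the determinant.

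Summing over the shift $c$ multiplies $Z$ by a constant. Hence Theorems~\ref{th:top} and~\ref{th:domino}, with \eqref{eq:laplace} applied to $\Omega_\tau$, give
$$\log Z=\mathcal I_\tau/\ep-\tfrac12\log\det(1-f''\Omega_\tau'')+\Theta(u+\tau,X)-\tfrac12\tau^2+{\rm const}+O(\ep).$$

For $Z_E$, sum over all sets $S$ with weight $\omega(S)^2$. The sites are then occupied independently with probabilities $\rho(\ep s)$. The mean of $\upsilon$ is
$$\sum_s\rho(\ep s)(1-\rho(\ep s-2\ep))=\partial^2\Omega/2\ep-1+O(\ep).$$
So the sum of $\omega(S)^2(1+\tau^2\upsilon)$ is a constant times $\exp(2\Omega_\tau/\ep-\tau^2+O(\ep))$. Applying \eqref{eq:laplace} with $\ep/2$ in place of $\ep$ gives
$$\log Z_E=2\mathcal I_\tau/\ep-\tfrac12\log\det(1-f''\Omega_\tau'')-\tau^2+{\rm const}+O(\ep).$$
Therefore, up to a constant independent of $\tau$ and the $e_i$,
$$\mathcal W=\cV+\tau\,\partial\Theta+\tfrac12\tau^2\bigl(\partial^2\Theta+\tfrac12\dot\cV\bigr)+O(\ep).$$
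Lemmas~\ref{le:thin} and~\ref{le:W} complete the proof.
\end{proof}

\section{Estimates in large genus}\label{sec:large}
We finally show that one term dominates both the numerator and the denominator in Theorem~\ref{th:exact}. The idea of isolating one large factorial comes from \cite{Ag2}. Below, $C$ denotes absolute constants.

\begin{lem}\label{le:R}
At the solution of \eqref{eq:saddle}, and also to first order in $\eta$, we have $X_0=0$. Write the inverse series of $w$ as $x=w+\sum_{j\ge2}R_jw^{1-j}$, and let $m=j+\sum_{i\in J}k_i$. Then
$$|R_j[J]|\le C2^{-m/2}\Gamma(m),\qquad|\dot R_j[J]|\le Cm2^{-m/2}\Gamma(m).$$
\end{lem}
\begin{proof}
By \eqref{eq:laplace}, $X$ is the limit of the mean of $(\ep^{j+1}P_j)$ in the ensemble defining $Z_E$. The shift $c$ is symmetric and independent of $\lambda$, so $X_0=0$.

By Lagrange inversion, $R_{j+1}=-[x^{-1}]w^j/j$, which is the limit of the mean of $\ep^{j+1}j\mathbf f_j$. Its coefficients thus count connected torus covers. With weight $e^{-\ep\deg}$, the torus covers ramified in cycles of lengths $l_1,\dots,l_s\ge2$ have total weight asymptotic to $\frac12{\rm Vol}\cdot(\sum l_i)!\,\ep^{-1-\sum l_i}$. Here Vol is the volume of the Abelian stratum with zeros of orders $l_i-1$ \cite{EO1}. Aggarwal \cite{Ag2} proved that ${\rm Vol}\cdot\prod l_i=4+O(1/g)$ uniformly. The case $\mathbf f_1=|\lambda|$ follows by differentiating in $\ep$. We get $|R_j[J]|\le C2^{|J|-m}\Gamma(m)$, and $|J|\le m/2$.

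For $\dot R_j$ the covers are also weighted by a constant times their number of $2$-cycles. The mean of this number is at most twice the mean of $\sum h/\ell$. The latter is at most the genus, because it is at most the sum of the Lyapunov exponents \cite{EKZ}.
\end{proof}

We now describe three kinds of factors, called \emph{blocks}. Each has an \emph{index} and a \emph{weight}. By Lagrange inversion,
\begin{equation}\label{eq:wk}
w^k=x^k+\sum_{q\ge1}\frac{(-1)^q}{q!}\sum_{j_1,\dots,j_q\ge2}k(k-j+1)\cdots(k-j+q-1)R_{j_1}\cdots R_{j_q}x^{k-j},
\end{equation}
where $j=\sum j_s$. For $j\le k$ the numerical factor is at most $k^q/q!$ in absolute value. A factor $R_j[J]$ arising from $w^{k_i}$ is a \emph{side block}, with index $j$, weight $m$ as in Lemma~\ref{le:R}, and \emph{host} $i$.

By \eqref{eq:saddle} we have $\sum u_jx^j=\sum_{d_i\ \rm even}e_i[w^{k_i}]_+$. So each even singularity supplies a monomial $x^{a_i}$, and $a_i=k_i$ unless $i$ is a host. Each derivative $\partial$ supplies a further monomial with $a_i=0$, called a \emph{ghost}.

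Let $\beta_q=\sum_{l\ge0}(-1)^l(2l+1)^{-q-1}$ for even $q\ge0$, and $\beta_q=0$ otherwise. Then $\int x^qd\mu=\frac2\pi q!\beta_q$. For a set $J$ of monomials, Lagrange inversion shows that their coefficient in $\fm_j$ is
\begin{equation}\label{eq:mainblock}
\tfrac2\pi\Gamma(m)\beta_{m-|J|},\qquad m=j+\sum_{i\in J}a_i .
\end{equation}
This is a \emph{main block} of index $j$ and weight $m\ge1$. The formula extends to $j\le0$ if we integrate $[\xi^j/j]_+$, or $[\log(\xi/x)]_+$ for $j=0$.

Finally, $\Omega''_{ab}=\int x^{a+b}dx/(2\cosh^2V)$. Integrating by parts, and using $|\int x^qd\nu|\le2^{1-q}q!$, we see that the coefficient of $J$ in $\Omega''_{ab}$ is at most
\begin{equation}\label{eq:bulkblock}
4\cdot2^{|J|-m}\Gamma(m),\qquad m=a+b+1+\sum_{i\in J}a_i .
\end{equation}
This is a \emph{bulk block} of index $a+b+1$ and weight $m$.

For a vector $v\ge0$ with sum $|v|$, let $\cH(v)=\sum v_s\log(|v|/v_s)$. This quantity increases when an entry is split, and when two entries are brought closer with their sum fixed.

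\begin{lem}\label{le:count}
Let $m=(m_1,\dots,m_p)$ be positive integers with sum $N$.
\begin{enumerate}
\item We have $\prod\Gamma(m_s)\le C^p\,\Gamma(N)e^{-\cH(m)}$.
\item Let $\pi_s>0$ and $\sum\pi_s\le1$. Singularities other than poles can be placed in boxes, with the sum of the $k_i$ in box $s$ at most $v_s$, in at most $\prod\pi_s^{-2v_s/3}$ ways.
\item Put $\varpi(l)=\min\{(2lr+1)^{2l},(2N+1)^r\}$. If $r\le2N^{1/20}$, then for every fixed $C$,
$$\Sigma:=\sum_{1\le l\le N/2}(l+1)^C2^{l/6}\varpi(l)(l/N)^{l/3}=O(N^{-1/5}).$$
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is Stirling's formula, with $N\le p\max m_s$. For (2), expand $\prod_i\sum_s\pi_s^{2k_i/3}$, which is at most $1$ since $k_i\ge3/2$. In (3), the terms with $l\le2$ are $O(N^{-7/30})$. For $3\le l\le N^{1/15}$ the term is at most $(C'N^{-7/90})^l$. For larger $l$ it is at most $(l+1)^C(2N+1)^r2^{-l/6}$.
\end{proof}

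In the next statement $\bd$ is any list for which $N$ is an integer.

\begin{thm}\label{th:est}
If $r\le2N^{1/20}$ and $0\le a\le2$, then
$$\partial^a\Theta[\bd]=\tfrac2\pi\Gamma(N)\bigl(\beta_{N-n_e-a}+O(N^{-1/5})\bigr),$$
while $\log\det(1-f''\Omega'')[\bd]$ and $\dot\cV[\bd]$ are $O(N^{-1/5}\Gamma(N))$. For arbitrary $r$ we have $\partial\Theta[\bd]=O((2N)^r\Gamma(N))$.
\end{thm}
\begin{proof}
Expand each coefficient into products of blocks. Consider a term with $p$ blocks, $q$ of which are side blocks. Its weights $m_s$ add up to $N$. Call one block of maximal weight \emph{big}. Every other weight is at most $N/2$, and $\prod'$ will denote a product over these other blocks.

The choice of hosts, with the factors from \eqref{eq:wk}, contributes at most $N^q/q!$. We place hosts and ghosts freely, in at most $(2p)^{q+2}$ ways. Together these give at most $C^pN^q$. We will check the following two bounds.
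\begin{enumerate}
\item[(a)] The other singularities can be placed in at most
$$C^pe^{\frac23\cH(m)}\prod_{\rm side}(m_s/N)^{4/3}\prod{}'\varpi(m_s)$$
ways.
\item[(b)] Given the weights, all remaining choices and numerical factors contribute at most $C^p\prod'(m_s+1)^C$. An extra factor $N^C$ is allowed if the big block is not a main block.
\end{enumerate}
Since $N(m_s/N)^{4/3}\le m_s$, Lemma~\ref{le:count} then bounds the terms with $p$ blocks and a big main block by $C\Gamma(N)(C\Sigma)^{p-1}$. Any other big block, of weight $m_*$, carries a factor $2^{-m_*/2}\le2^{-N/6}\prod'2^{m_s/6}$. So those terms are exponentially small compared with $\Gamma(N)$. Up to the stated error, only the terms consisting of one main block survive.

\smallskip
{\bf Case (i): the determinant in \eqref{eq:Theta}.} Expand its logarithm in cyclic products of $d$ entries of $\mathsf K$ and $d$ entries of $\mathsf S$. By \eqref{eq:K}, each term of $\mathsf K_{ij}$ is a product of two coefficients of $y^{\pm1}$, whose indices have sum $i+j+1$ and lie between $i+1$ and $j$. Each coefficient is a sum of products of main blocks. By \eqref{eq:S}, $\mathsf S_{ij}$ is a signed sum of at most $2\min(i+1,j)+1$ products $H_lH_{l'}$, in which $(l/2,l'/2)$ is at least as unbalanced as $(i+1,j)$.

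Let $v$ list the $2d$ half-indices of the factors $H$, and let $o$ list the indices of the main blocks. Then $|v|=|o|$, $\cH(v)\le\cH(o)$ and $\max v\ge\max o$. The odd singularities are distributed among the factors $H$. By Lemma~\ref{le:count}(2), those that are neither poles nor hosts can be placed in at most
$$e^{\frac23\cH(v)}\le e^{\frac23\cH(o)}\le\prod_{\rm main}(N/m_s)^{2o_s/3}$$
ways. The poles can be placed in at most $\min\{(r+1)^{2(|v|-\max v)},(2d)^r\}\le\prod'\varpi(m_s)$ ways. A block of index $j_s$ receives even singularities whose $k_i$ sum to at most $m_s-j_s$. These give $\prod(N/m_s)^{2(m_s-j_s)/3}$. Side blocks have $j_s\ge2$, so (a) follows.

For (b), the indices of the other blocks determine that of a big main block. The ordered list of main blocks is cut into $2d$ groups in at most $C^p$ ways. Two groups with index sums $l,l'$ come from at most $2\min(l,l')+2$ pairs $(i,j)$. The choices in the factors $\mathsf S$ are bounded by the product of $2l+1$ over all the numbers $l=i+1$ and $l=j$, with any one of them omitted. We omit the larger number of the pair containing the big block. The smaller one is at most the sum of the other indices in that pair. This proves (b).

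A single main block requires $d=1$ and $j=0$. It gives \eqref{eq:mainblock} with $m=N$ and $|J|=n_e+a$.

\smallskip
{\bf Case (ii): the sum $\sum l\,t_lt_{-l}$.} There are two odd singularities, and all blocks are side blocks hosted by them. The numerical factor in \eqref{eq:wk} is now at most $N^q/q!$. Both bounds hold, with (a) coming directly from Lemma~\ref{le:count}(2).

\smallskip
{\bf Case (iii): the term $\Theta_0$.} Here all singularities are even. In each order the integrand is a symmetric polynomial. Expanding it for $|x|\gg|x'|$, we find that it equals
$$[\log(\xi(x)/x)]_++\sum_{l\ge1}l\,\Bigl[\frac{\xi(x)^{-l}}{-l}\Bigr]_+\frac{\xi(x')^l}{l}.$$
By symmetry we keep only the monomials whose degree in $x$ is at least their degree in $x'$, doubling when the inequality is strict. The first summand has one main block, and (a) and (b) hold as before. Since $\mu$ has mass $1/2$, it gives the stated leading term when there is no side block.

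The other summands have main blocks of indices $-l$ and $l$. Let their weights be $m'$ and $m''$, and let them receive $n'$ and $n''$ singularities other than hosts. The degree in $x$ is at most $m'-n'$. Since $m''\ge l+2n''$, the degree in $x'$ is at least $l+n''-q-2$. Therefore
$$l+n'+n''\le m'+q+2 .$$
Together with $l\le m''$, this gives (b).

For (a), first treat the two blocks as one box, and then split it. If $m''\le m'$, the capacities $(m'+l,m''-l)$ are more unbalanced than $(m',m'')$, so there are at most $e^{\frac23\cH(m',m'')}$ splittings. If $m'<m''$, there are at most $2^{m'+q+2}$, and $\cH(m',m'')\ge2m'\log2$. Thus (a) holds.

\smallskip
{\bf Case (iv): the determinant in \eqref{eq:V}.} Again all singularities are even. We have $f''_{ab}=-\sum e_ik_i[x^{a+b+1}]w^{k_i}$. A term is a cycle of bulk blocks, with one singularity between any two consecutive blocks. Each of these singularities costs a factor at most $\sum k_i=N$. In \eqref{eq:bulkblock}, $|J|$ is at most $m/2$ plus the number of hosts and ghosts in $J$, which gives the factor $2^{-m/2}$. Bound (b) is clear. Lemma~\ref{le:count}(2) gives (a), with a further factor $(m_s/N)^{2j_s/3}$ for a bulk block of index $j_s$.

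For $j_s\ge2$ this factor absorbs the cost $N$, as it did for side blocks. For $j_s=1$ a factor $N^{1/3}m_s^{2/3}$ remains. The sum over $m_s\ge2$ is still $O(N^{-1/3})$, while a block of weight $1$ contributes $O(1)$. Two consecutive blocks of weight $1$ force the singularity between them to be a host, since $k_i\ge2$. So at most half of all blocks have weight $1$, and the sum over $p$ converges as before. The big block is never a main block, so the total is exponentially small.

\smallskip
The terms of $\dot\cV$ arise from these four cases by replacing one $R_j$ with $\dot R_j$, or by adding two ghosts to a bulk block. Lemma~\ref{le:R} shows that the same bounds hold, and none of these terms is a single main block. For the last claim, bound the placements of the poles by $(2N)^r$ and use $\Sigma$ with $r=0$. Only finitely many lists have $N$ below a given bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
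We have $N\ge g$, so $r\le N^{1/20}$. The integer $N-n_e$ is even and at least $N/2$. By Theorem~\ref{th:est}, both $\cV[\bd]$ and $\partial^2\Theta[\bd]$ equal $\frac2\pi\Gamma(N)(1+O(N^{-1/5}))$, and $\dot\cV[\bd]$ falls within the error.

Next, $(\partial\Theta)^2[\bd]=\sum_J\partial\Theta[J]\,\partial\Theta[J^c]$ and $\partial\Theta[\emptyset]=0$. Let $J$ be the part with the smaller sum $l=\sum_Jk_i$, and let it contain $r_J\le2l$ poles. By Theorem~\ref{th:est} the summand is $O((2l)^{r_J}\Gamma(l)\Gamma(N-l))$. The choices of poles, weighted by $(2l)^{r_J}$, contribute at most $\varpi(l)$. The other choices contribute at most $e^{\frac23\cH(l,N-l)}$. By Lemma~\ref{le:count} the total is $O(\Sigma\,\Gamma(N))$. Theorem~\ref{th:exact} now gives $\ca(\mathcal Q(\bd))=\frac14+O(N^{-1/5})$ for the whole stratum.

For $g\ge5$, a disconnected stratum has one hyperelliptic and one non-hyperelliptic component, and at most four singularities \cite{La}. The hyperelliptic component has volume at most $C^N/N!$ \cite[Proposition~1]{G2}, and its constant is $O(g)$ by \eqref{eq:EKZ}. The volume of the stratum is $\cV[\bd]/\Gamma(N)$ up to a normalizing factor $e^{O(N)}$ \cite{G2}, so it is at least $C^{-N}$. The constant of the stratum is the volume-weighted mean of the constants of its components. Removing the hyperelliptic component therefore changes it by much less than $N^{-1/5}$.
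\end{proof}

\end{document}
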